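\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\bep}{\overline\varepsilon}
\newcommand{\pa}{\widehat\partial}
\newcommand{\Lg}{|\log\varepsilon|}

\title{Classification of two-bubble solutions for the energy-critical wave equation in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the pure two-bubbles of the focusing energy-critical wave equation in space dimension $6$, with no symmetry assumption. The bubbles have the same sign, and there are two possible behaviors. Either one bubble converges and the other concentrates exponentially at an arbitrary point, or both concentrate at distinct points at the same rate $c/|t|$. All these behaviors occur, and the solutions with given asymptotics form exactly a two-dimensional family. Each of them is axially symmetric, and is radial if the bubbles are asymptotically concentric.
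\end{abstract}

\maketitle

\section{Introduction}
\subsection{Energy critical NLW}
We study real solutions of
\begin{equation}\label{nlw}
\partial_t^2u=\Delta u+f(u),\qquad f(u):=|u|u,\qquad (t,x)\in\bR\times\bR^6 .
\end{equation}
We write $\bs u=(u,\dot u)\in\cE:=\dot H^1\times L^2$. The conserved energy is $E(\bs u):=\int\frac12\dot u^2+\frac12|\nabla u|^2-\frac13|u|^3$. A solution on an interval $K$ is a function $\bs u\in C(K;\cE)$ satisfying \eqref{nlw}, with $u\in L^2_{\rm loc}(K;L^4)$. The Strichartz estimate \cite{KT}
\begin{equation}\label{str}
\|\bs v\|_{L^\infty(K;\cE)}+\|v\|_{L^2(K;L^4)}\lesssim\|\bs v(t_0)\|_\cE+\|\partial_t\bs v-(\dot v,\Delta v)\|_{L^1(K;\cE)}
\end{equation}
gives local well-posedness by contraction, and a solution can be continued as long as its $L^2L^4$ norm is finite.

For $q=(\lambda,y)\in(0,\infty)\times\bR^6$ let $\psi_q(x):=\lambda^{-2}\psi((x-y)/\lambda)$. The \emph{bubbles} are the stationary solutions $\pm W_q$, where $W(x):=(1+|x|^2/24)^{-2}$. Two bubbles are decoupled when
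\[
\ep=\ep(q_1,q_2):=\frac{\lambda_1\lambda_2}{\rho^2},\qquad \rho^2:=\lambda_1^2+\lambda_2^2+\frac{|y_1-y_2|^2}{24},
\]
is small. A solution on $(T_-,T_0]$, $T_-\ge-\infty$, is a \emph{pure two-bubble} if there are signs $\iota_j$ and continuous functions $q_j(t)$ such that
\[
\|\bs u(t)-(\iota_1W_{q_1(t)}+\iota_2W_{q_2(t)},0)\|_\cE+\ep(q_1(t),q_2(t))\to0\qquad\text{as }t\to T_- .
\]

Jendrej \cite[Theorem 1]{J19} constructed one such solution. It is radial, with $\lambda_2=1$ and $\lambda_1=\kappa^{-1}e^{\kappa t}$, where $\kappa:=\sqrt{5/4}$. He also excluded radial two-bubbles with opposite signs \cite{J18}. Soliton resolution for radial solutions of \eqref{nlw} was proved in \cite{CDKM,JLres}. Radial pure multi-bubbles with at least two bubbles do not exist in dimensions $4$ and $5$ \cite{Zh}. Bubbles concentrating at distinct points were constructed in dimension $5$ by Jendrej and Martel \cite{JM} and in dimension $4$ in \cite{GJZ}. In dimension $5$, see also \cite{JZZ} for rigidity of the rates under assumptions on the signs, scales and centers, and \cite{MM} for the classification of multi-solitons. For equivariant wave maps, Jendrej and Lawrie \cite{JL18,JL23} described the two-bubble dynamics and proved uniqueness in the classes $k\ge4$, and longer towers were constructed in \cite{HK,KP}.

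In this paper we find all the pure two-bubbles of \eqref{nlw}. A \emph{model trajectory} is a pair $q^*=(q_1^*,q_2^*)$ of one of the following two types.

\smallskip\noindent
\textbf{Type I.} For $\mu,\ell>0$ and $z_1,z_2\in\bR^6$, possibly equal,
\[
q_1^*(t)=(\ell e^{\kappa_*t},z_1),\qquad q_2^*(t)=(\mu,z_2),\qquad\kappa_*:=\kappa\,W_{(\mu,z_2)}(z_1)^{1/2}.
\]
\textbf{Type II.} For $t_0\in\bR$ and $z_1,z_2\in\bR^6$ with $d:=|z_1-z_2|>0$,
\[
q_j^*(t)=\Big(\frac{d^2}{6\sqrt{10}\,(t_0-t)},\ z_j+\frac{8d^2\,(z_{3-j}-z_j)}{45\,(t_0-t)^2}\Big),\qquad j=1,2 .
\]
Let $\cM(q^*)$ be the set of maximal solutions defined near $-\infty$ such that
\begin{equation}\label{Mdef}
\|\bs u(t)-(W_{q_1^*(t)}+W_{q_2^*(t)},0)\|_\cE=o(|t|^{-1})\qquad\text{as }t\to-\infty .
\end{equation}

\begin{mainthm}\label{thm1}
Let $\bs u$ be a pure two-bubble. Then $T_-=-\infty$, $\iota_1=\iota_2$, and $\iota_1\bs u\in\cM(q^*)$ for some model trajectory $q^*$. This trajectory is unique, up to exchanging the indices in type II.
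\end{mainthm}

\begin{mainthm}\label{thm2}
For every model trajectory $q^*$, the set $\cM(q^*)$ is a two-dimensional family. More precisely, there exist $T_*$ and sets $\Gamma_T$, $T\le T_*$, of solutions defined at least on $(-\infty,T]$, with the following properties.
\begin{enumerate}
\item $\Gamma_T\subset\Gamma_{T'}$ for $T'\le T$, and $\bigcup_T\Gamma_T=\cM(q^*)$.
\item $\{\bs u(T):\bs u\in\Gamma_T\}\subset\cE$ is the bi-Lipschitz image of a non-empty open rectangle of $\bR^2$. The two coordinates are the unstable modes of the two bubbles.
\item Every $\bs u\in\cM(q^*)$ is invariant under all isometries of $\bR^6$ fixing $z_1$ and $z_2$.
\end{enumerate}
\end{mainthm}

\begin{remark}
The error in \eqref{Mdef} is in fact exponentially small in type I and $O(|t|^{-3/2})$ in type II. Counting the parameters of $q^*$, the two types give families of dimension $16$ and $15$.
\end{remark}
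\begin{remark}
The solution of \cite{J19} has type I with $z_1=z_2=0$, $\mu=1$ and $\ell=1/\kappa$. Up to sign, scaling and time translation, the radial two-bubbles are exactly the elements of this set $\cM(q^*)$. They form a two-parameter family, so the solution of \cite{J19} is not unique.
\end{remark}
\begin{remark}
We do not treat Lorentz-boosted bubbles, three or more bubbles, or the behavior in the other time direction. The results of \cite{J19} on wave maps and Yang--Mills fields are not considered here.
\end{remark}

The proof has three steps. We first obtain the two regimes, up to factors $1+o(1)$, from conservation of energy and a virial inequality. We use the virial-corrected momenta of \cite{JL18}, and we modulate along the unstable manifold of each bubble as in \cite{J18,Zh}. No relation between the scales or the centers is assumed. The key point is a Riccati inequality showing that $\ep$ is essentially increasing.

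Next we prove a linear estimate, using a mixed energy-virial functional as in \cite{RS,J19}. It shows that the remainder is almost of size $\ep^2$. Existence then follows from the compactness scheme of \cite{Me,Ma} and a topological argument as in \cite{CMM}.

Finally we apply the same linear estimate to the difference of two solutions. In contrast with \cite{JL23}, neither solution needs to be more regular than $\cE$, because the nonlinear terms are handled by \eqref{str} on short intervals. The estimate loses almost a factor $\ep^{-1}$ when we compare the remainders. We recover it by correcting the modulation parameters so that their equations are almost closed.

\subsection{Structure of the paper}
Section~\ref{s2} contains the modulation theory. Section~\ref{s3} identifies the two regimes. Theorem~\ref{thm1} is proved in Section~\ref{s4} and Theorem~\ref{thm2} in Section~\ref{s5}.

\subsection{Notation}
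The bracket $\la\cdot,\cdot\ra$ is the $L^2$ pairing, and $\omega(\bs v,\bs w):=\la v,\dot w\ra-\la\dot v,w\ra$. We set $\Lambda:=2+x\cdot\nabla$ and $\Lambda_0:=3+x\cdot\nabla$. For $j\in\{1,2\}$, the letter $i$ always denotes $3-j$. We fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi(x)=1$ for $|x|\le1$ and $\chi(x)=0$ for $|x|\ge2$, depending only on $|x|$.

All the remainders below solve the free wave equation with a source in $L^1_{\rm loc}\cE$. The formulas for the derivatives of quadratic functionals therefore hold almost everywhere, by approximating the data and the source with smooth functions.

\section{Modulation near a sum of two bubbles}\label{s2}
\subsection{The linearized operator and the unstable manifold}
We recall standard facts about $L:=-\Delta-2W$, see \cite{Rey,DM,J18}. Its kernel in $\dot H^1$ is spanned by $P^0:=-\Lambda W$ and $P^l:=-\partial_lW$, $1\le l\le6$. It has one negative eigenvalue $-\nu^2$, which is simple, with a radial, exponentially decaying eigenfunction $Y$, $\|Y\|_{L^2}=1$. We fix $Z^0,\dots,Z^6\in C_0^\infty$ with $\la Z^\alpha,P^\beta\ra=\delta_{\alpha\beta}$ and $\la Z^\alpha,Y\ra=0$, such that $Z^0$ is radial and $(Z^1,\dots,Z^6)$ is $x$ times a radial function. Then $L\ge0$ on $Y^\perp$, and $\la Lv,v\ra\gtrsim\|\nabla v\|_{L^2}^2$ if $v$ is orthogonal to $Y$ and to all the $Z^\alpha$.

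Given $q_1,q_2$, we write $W_j:=W_{q_j}$ and use the $L^2$-normalized profiles
\[
P_j:=\lambda_j^{-1}P_{q_j}=\partial_qW_j,\qquad Z_j:=\lambda_j^{-1}Z_{q_j},\qquad Y_j:=\lambda_j^{-1}Y_{q_j},
\]
where $P$ and $Z$ have seven components. We also set $\alpha_j^\pm(\bs v):=\la Y_j,\nu\lambda_j^{-1}v\pm\dot v\ra$. The Gram matrix $M$ of $P_j$ is diagonal, $M=\operatorname{diag}(M_0,M_1,\dots,M_1)$, and does not depend on $q_j$. Hence its Christoffel symbols vanish:
\begin{equation}\label{chr}
\la P_j^\alpha,\partial_{q^\beta}P_j^\gamma\ra=0 .
\end{equation}
Evaluating Beta integrals gives $2\|W\|_{L^2}^2/M_0=\kappa^2$ and $\|W\|_{L^2}^2/M_1=60$.

The next lemma parametrizes the special solutions of \cite{DM,LZ}. Let $\mathcal B$ be the Banach algebra of radial $C^4$ functions whose derivatives of order at most $4$ are $O((1+|x|)^{-12})$. Let $\mathcal X(\bs u):=(\dot u,\Delta u+f(u))$.

\begin{lemma}\label{man}
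There is a function $V(a)=W+aY+O(a^2)$, with $V(a)-W$ analytic in $\mathcal B$ near $a=0$, such that $\bs V(q,a)=(V,\dot V):=\big(V(a)_q,\lambda^{-1}(\nu a\partial_aV(a))_q\big)$ satisfies
\begin{equation}\label{flow}
\mathcal X(\bs V)=\frac{\nu a}\lambda\partial_a\bs V,\qquad E(\bs V)=E(W,0),\qquad\omega(\partial_\tau\bs V,\partial_{\tau'}\bs V)=0\quad\text{for }\tau,\tau'\in\{q^0,\dots,q^6,a\}.
\end{equation}
\end{lemma}
\begin{proof}
For $n\ge2$, the operator $(-\Delta+n^2\nu^2)^{-1}$ is a convolution of norm $O(n^{-2})$ on $\mathcal B$, and its composition with multiplication by $W$ is compact. Since $L+n^2\nu^2$ is injective, its inverse is bounded on $\mathcal B$ uniformly in $n$. Set $\Phi_1:=Y$ and $\Phi_n:=(L+n^2\nu^2)^{-1}\sum_{0<l<n}\Phi_l\Phi_{n-l}$. Comparison with the Catalan numbers gives $\|\Phi_n\|_{\mathcal B}\le C^n$. For small $a$, the function $V(a):=W+\sum a^n\Phi_n$ is comparable to $W$ and solves $(\nu a\partial_a)^2V=\Delta V+V^2$. This is the first identity.

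The second follows because $\bs V(q,ae^{\nu t/\lambda})$ is a solution converging to $(W_q,0)$ as $t\to-\infty$. Differentiating it gives $0=\partial_\tau E(\bs V)=\frac{\nu a}\lambda\omega(\partial_a\bs V,\partial_\tau\bs V)$. The other pairings vanish by parity.
\end{proof}

We will constantly use the bounds
\begin{equation}\label{ptw}
|V|\lesssim W_q,\qquad\lambda^{-2}|V-W_q|+\lambda^{-1}|\dot V|\lesssim|a|W_q^2 .
\end{equation}
They remain true after up to three derivatives $\lambda\partial_q$ or $\partial_a$, except that $\partial_a$ removes the factor $|a|$.

\subsection{Interaction and coercivity}
Let $I(q_1,q_2):=\la\nabla W_1,\nabla W_2\ra=\int W_1^2W_2=\int W_1W_2^2$.

\begin{lemma}\label{int}
For small $\ep$,
\[
\|W_1W_2\|_{L^1}\lesssim\lambda_1\lambda_2\ep,\qquad\|W_1W_2\|_{L^{3/2}}\lesssim\ep^2\Lg,\qquad\|W_1W_2\|_{L^2}\lesssim\ep^2/\min\lambda_j .
\]
Moreover, $I$ is a function of $\ep$ only, and $I=\frac12\kappa^2M_0\,\ep^2(1+O(\ep^2\Lg))$. This expansion can be differentiated with respect to $\log\ep$.
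\end{lemma}
\begin{proof}
Let $\rho_j(x):=\lambda_j+|x-y_j|$. Then $W_j\sim\lambda_j^2\rho_j^{-4}$ and $\rho_1+\rho_2\gtrsim\rho$. Hence
\begin{equation}\label{prod}
W_1W_2\lesssim\ep^2\rho_j^{-4}\min(1,\rho/\rho_j)^4\qquad\text{where }\rho_j\le\rho_i,
\end{equation}
and the three bounds follow by integration. The conformal group preserves the $\dot H^1$ product. It acts on the bubbles through the hyperbolic isometries of the half-space $\{(y/\sqrt{24},\lambda)\}$, and $1/\ep$ is twice the hyperbolic cosine of the distance. So we may assume $q_1=(\lambda,0)$ and $q_2=(1,0)$ with $\lambda<1$. Then $\ep=\lambda/(1+\lambda^2)$ and $I=\lambda^2\int W(x)^2W(\lambda x)\,dx$, which gives the expansion.
\end{proof}

Let $\bs V_j:=\iota_j\bs V(q_j,a_j)$. If $\iota_j=-1$, we also change the signs of $P_j$, $Y_j$ and $Z_j$. We set
\[
U:=V_1+V_2,\qquad\cL:=-\Delta-f'(U),\qquad G:=f(U)-f(V_1)-f(V_2).
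\]
Then $|G|\lesssim W_1W_2$ and $|f'(U)-f'(V_j)|\lesssim W_i$. If both signs are positive, then $G=2V_1V_2$ and $f'(U)=2U$.

\begin{lemma}\label{coer}
If $\ep+|a_1|+|a_2|$ is small, then for all $v\in\dot H^1$
\[
\la\cL v,v\ra\ge c\|\nabla v\|_{L^2}^2-C\sum_j\lambda_j^{-2}\big(\la Y_j,v\ra^2+|\la Z_j,v\ra|^2\big).
\]
\end{lemma}
\begin{proof}
Otherwise there are sequences with $\ep+|a_1|+|a_2|\to0$ and $\|\nabla v_n\|_{L^2}=1$, such that the sum above tends to $0$ and $\limsup\la\cL v_n,v_n\ra\le0$. Let $v^j$ be a weak limit of $v_n$ rescaled around the $j$-th bubble. It is orthogonal to $Y$ and $Z$. Since $\ep\to0$, we have $\sum_j\|\nabla v^j\|_{L^2}^2\le1$. Also $\limsup\int f'(U)v_n^2\le\sum_j\int2W(v^j)^2\le1-c$, a contradiction.
\end{proof}

\subsection{The virial operator}
The following is a variant of the localization in \cite[Section 3]{J19}. Given a small $\eta>0$, let $\theta(x):=\chi\big(\log_+|x|/\log R_0\big)^2$ with $R_0=R_0(\eta)$ large. Set
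\[
Av:=\theta\,x\cdot\nabla v+\tfrac12\operatorname{div}(\theta x)v,\qquad A_j(v_{q_j}):=\lambda_j^{-1}(Av)_{q_j}.
\]
The operator $A_j$ is antisymmetric. Both $A_j$ and $\lambda_j\partial_qA_j$ are bounded from $\dot H^1$ to $L^2$, with bounds depending on $\eta$.

\begin{lemma}\label{vir}
Let $\iota_1=\iota_2=1$. For $R_0$ large, $\|(1-\theta)P^0\|_{L^2}\le\eta$ and
\begin{equation}\label{vir1}
\|A_jP_j+\partial_\lambda P_j\|_{L^2}\le\eta/\lambda_j .
\end{equation}
Fix $K>0$. If $\lambda_j\le K\lambda_i$ and $\ep+|a_1|+|a_2|$ is small in terms of $\eta$ and $K$, then
\begin{gather}
\la A_jv,\cL v\ra\ge-\la P_j^0,v^2\ra-\frac C{\lambda_j}\Big(\eta\|\nabla v\|_{L^2}^2+\lambda_j^{-2}\la Y_j,v\ra^2\Big),\label{vir2}\\
\|A_j\partial_qV_i\|_{L^2}+\lambda_i^{-1}\|A_j\partial_aV_i\|_{L^2}\lesssim_{\eta,K}\ep^2/\lambda_j,\label{vir3}
\end{gather}
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
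The first two bounds hold because $A=\Lambda_0$ for $|x|\le R_0$ and $|P^\alpha|\lesssim W$. With $B:=\theta x$, integration by parts gives
\[
\la Av,Lv\ra=\int\sum_{l,m}\partial_lB_m\,\partial_lv\,\partial_mv-\frac14\int(\Delta\operatorname{div}B)v^2+\int\theta(\Lambda W-2W)v^2 .
\]
The right side defines the left side for $v\in\dot H^1$. We have $|x|^n|\nabla^n\sqrt\theta|\lesssim1/\log R_0$ for $n=1,2,3$. By Hardy's inequality, the right side therefore equals
\[
\la L(\sqrt\theta v),\sqrt\theta v\ra+\int(\Lambda W)v^2+O(\eta)\|\nabla v\|_{L^2}^2 .
\]
The first term is at least $-\nu^2\la Y,\sqrt\theta v\ra^2$. This proves \eqref{vir2} with $-\Delta-2W_j$ in place of $\cL$. On the support of $A_j$ we have $\rho_i\sim\rho\gg\lambda_j$, so $W_i\sim\ep^2\lambda_j^{-2}$. Together with \eqref{ptw}, this gives \eqref{vir3} and shows that the potential $2(U-W_j)$ is negligible in \eqref{vir2}.
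\end{proof}

\subsection{Modulation}
We declare each index $j$ either \emph{free} or \emph{frozen}, and decompose
\begin{equation}\label{dec}
\bs u=\bs V_1+\bs V_2+\bs g,\qquad\la Z_j,g\ra=0,\qquad
\begin{cases}\alpha_j^+(\bs g)=0&\text{if $j$ is free},\\ a_j=0&\text{if $j$ is frozen}.\end{cases}
\end{equation}
Let $\Xi:=\ep+\|\bs g\|_\cE$. Consider the Jacobian of $(\lambda_j^{-1}\la Z_j,g\ra,\alpha_j^+(\bs g))_{j}$ with respect to the variations $(\delta q_j/\lambda_j,\delta a_j)_{j}$. By Lemma~\ref{int} it is a constant invertible diagonal matrix, up to $O(|a_1|+|a_2|+\Xi)$. Hence, near a sum of two decoupled bubbles, \eqref{dec} exists and is locally unique. In these normalized variables it is uniformly Lipschitz in $\bs u$. Along a solution the parameters are $C^1$. We define
\begin{gather*}
m_j:=\lambda_ja_j'-\nu a_j,\qquad\pa_j:=q_j'\cdot\partial_q+\lambda_j^{-1}m_j\partial_a,\qquad R:=f(U+g)-f(U)-f'(U)g,\\
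p_j:=M^{-1}\omega(\partial_q\bs V_j,\bs g),\qquad b_j:=p_j^0,\qquad\ell_j:=\lambda_j^{-1}\omega(\partial_a\bs V_j,\bs g)=-\alpha_j^-(\bs g)+O(|a_j|\Xi).
\end{gather*}
The \emph{unstable mode} is $c_j:=a_j$ if $j$ is free, and $c_j:=\alpha_j^+(\bs g)$ if $j$ is frozen. We have $|R|\lesssim g^2$. If $U>0$, then
\begin{equation}\label{Rg}
|R-g^2|\le2g^2\,\mathbf 1_{|g|>U}.
\end{equation}
By \eqref{flow}, the remainder solves
\begin{equation}\label{geq}
\partial_t\bs g=(\dot g,-\cL g+G+R)-\pa_1\bs V_1-\pa_2\bs V_2 .
\end{equation}

\begin{lemma}\label{mod}
For $\tau\in\{q^0,\dots,q^6,a\}$ we have
\begin{align}
0&=\la Z_j,\dot g-\pa_1V_1-\pa_2V_2\ra+\la(q_j'\cdot\partial_q)Z_j,g\ra,\label{idZ}\\
\tfrac d{dt}\alpha_j^+(\bs g)&=\tfrac\nu{\lambda_j}\alpha_j^+(\bs g)+(q_j'\cdot\partial_q\alpha_j^+)(\bs g)-\alpha_j^+(\pa_1\bs V_1+\pa_2\bs V_2)\notag\\
&\qquad+\la Y_j,G+R+(f'(U)-2W_j)g\ra,\label{ida}\\
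\tfrac d{dt}\omega(\partial_\tau\bs V_j,\bs g)&=-\partial_\tau\big(\tfrac{\nu a_j}{\lambda_j}\big)\lambda_j\ell_j+\omega(\pa_j\partial_\tau\bs V_j,\bs g)-\omega(\partial_\tau\bs V_j,\pa_i\bs V_i)\notag\\
&\qquad+\la\partial_\tau V_j,G+R+(f'(U)-f'(V_j))g\ra.\label{idw}
\end{align}
Consequently,
\begin{gather}
|q_j'-\la Z_j,\dot g\ra|+|m_j|+|\lambda_jc_j'-\nu c_j|\lesssim(|a_j|+\Xi)\Xi,\label{speed}\\
|\lambda_j\ell_j'+\nu\ell_j|\lesssim\Xi^2 .\label{ell}
\end{gather}
\end{lemma}
\begin{proof}
The first two identities follow from \eqref{geq}. Differentiating \eqref{flow} gives
\[
\mathrm D\mathcal X(\bs V)\partial_\tau\bs V=\tfrac{\nu a}\lambda\partial_a\partial_\tau\bs V+\partial_\tau\big(\tfrac{\nu a}\lambda\big)\partial_a\bs V .
\]
Since $\mathrm D\mathcal X(\bs V)$ is antisymmetric for $\omega$ and $\omega(\partial_\tau\bs V_j,\pa_j\bs V_j)=0$, we obtain \eqref{idw}.

By \eqref{ptw} and Lemma~\ref{int},
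\[
|\la Z_j,\pa_iV_i\ra|+\lambda_j|\alpha_j^+(\pa_i\bs V_i)|+|\omega(\partial_a\bs V_j,\pa_i\bs V_i)|\lesssim\ep(|q_i'|+|m_i|).
\]
Up to $O(|a_j|(|q_j'|+|m_j|))$, we have $\la Z_j,\pa_jV_j\ra=q_j'$ and $\lambda_j\alpha_j^+(\pa_j\bs V_j)=2\nu m_j$. Finally,
\[
\int W_j\big(|G|+|R|+W_i|g|\big)\lesssim\ep^2+\Xi^2+\ep^2\Lg\,\Xi\lesssim\Xi^2 .
\]
Thus \eqref{idZ} and, for free indices, \eqref{ida} form a uniformly invertible linear system for $q_j'$ and $m_j$. This gives \eqref{speed}; for a frozen index, $m_j=0$ and \eqref{ida} is the equation for $c_j$. Taking $\tau=a$ in \eqref{idw} gives \eqref{ell}.
\end{proof}

\section{The two regimes}\label{s3}
In this section $\bs u$ is a pure two-bubble and both indices are free. Limits are taken as $t\to T_-$, so $\Xi\to0$, $a_j\to0$ and $E(\bs u)=2E(W,0)$. We write $\lambda:=\min\lambda_j$ and $\overline\phi(t):=\sup_{s\le t}\phi(s)$.

\subsection{Expansion of the energy}
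\begin{lemma}\label{sign}
We have $\iota_1=\iota_2$. Moreover $\Xi\lesssim\bep$, $|\ell_j|\lesssim\bep^2$, $\alpha_j^-(\bs g)=o(\bep)$, and
\begin{equation}\label{en}
\|\dot g\|_{L^2}^2+c\|\nabla g\|_{L^2}^2\le\kappa^2M_0\,\ep^2+o(\bep^2).
\end{equation}
\end{lemma}
\begin{proof}
Since $\ell_j\to0$, \eqref{ell} gives $|\ell_j|\lesssim\overline\Xi^2$, and so $\alpha_j^-(\bs g)=o(\overline\Xi)$. We have
\[
\tfrac13\big(|U|^3-|V_1|^3-|V_2|^3\big)=f(V_1)V_2+f(V_2)V_1+O((W_1W_2)^{3/2}).
\]
By \eqref{ptw} and Lemma~\ref{int}, $E(\bs V_1+\bs V_2)=2E(W,0)-\iota_1\iota_2I+o(\ep^2)$. Also $\la\mathrm DE(\bs V_j),\bs g\ra=\nu a_j\ell_j$ by \eqref{flow}, and $\la G,g\ra=o(\Xi^2)$. Taylor expansion of $E(\bs u)$ and Lemma~\ref{coer} now give
\[
\|\dot g\|_{L^2}^2+c\|\nabla g\|_{L^2}^2\le2\iota_1\iota_2I+o(\overline\Xi^2).
\]
Opposite signs would imply $\Xi=o(\overline\Xi)$, which is impossible because $\Xi>0$. So the signs agree, and the other claims follow.
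\end{proof}

From now on $\iota_1=\iota_2=1$. Take $\tau=q$ in \eqref{idw}. Using Lemmas~\ref{int} and \ref{sign}, \eqref{ptw}, \eqref{Rg} and \eqref{speed}, we obtain
\begin{equation}\label{peq}
Mp_j'=\partial_{q_j}I+\la(q_j'\cdot\partial_q)P_j,\dot g\ra+\la P_j,g^2\ra+o(\bep^2/\lambda_j).
\end{equation}
In particular $|p_j'|\lesssim\bep^2/\lambda_j$. Since $Mp_j=\la P_j,\dot g\ra+o(\bep)$ and $\la P_1,P_2\ra=O(\ep)$, \eqref{en} gives
\begin{equation}\label{bb}
b_1^2+b_2^2\le\kappa^2\ep^2+o(\bep^2).
\end{equation}

\subsection{Monotonicity of the interaction}
\begin{lemma}\label{corr}
For every small $\eta>0$ there are functions $\xi_j=(1+o(1))\lambda_j$ and $\beta_j=b_j+o(\bep)$ with the following property. Let $e:=\ep((\xi_1,y_1),(\xi_2,y_2))$. Near $T_-$, with an absolute constant $C$,
\[
|\xi_j'-\beta_j|\le C\eta\bep,\qquad\Big|\frac{e'}e-\frac{\beta_1}{\xi_1}-\frac{\beta_2}{\xi_2}\Big|\le\frac{C\eta\bep}\lambda,\qquad\beta_j'\ge\frac{\kappa^2e^2}{\xi_j}-\frac{C\eta\bep^2}\lambda .
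\]
\end{lemma}
\begin{proof}
Set
\[
\xi_j:=\lambda_j+\frac{\la\lambda_j^{-1}(\theta P^0)_{q_j},g\ra}{\la\theta P^0,P^0\ra},\qquad\beta_j:=b_j-M_0^{-1}\chi(\eta\lambda_j/\lambda_i)\la A_jg,\dot g\ra .
\]
When we differentiate $\xi_j$ using \eqref{geq}, the term $\lambda_j'$ cancels and the terms $y_j'$ vanish by parity. What remains is $\la\lambda_j^{-1}(\theta P^0)_{q_j},\dot g\ra/\la\theta P^0,P^0\ra+o(\bep)$, which gives the first bound. Since $\lambda/\rho\le\sqrt\ep$, the derivatives of $\log\rho$ are $o(1/\lambda)$. This gives the second bound, and also $M_0^{-1}\partial_{\lambda_j}I=\kappa^2\ep^2/\lambda_j+o(\ep^2/\lambda)$.

If $\lambda_j\ge\lambda_i/\eta$, then $|b_j'|+e^2/\xi_j\lesssim\eta\bep^2/\lambda$. The term in which the cut-off is differentiated is $O_\eta(\bep^3/\lambda)$. So it suffices to prove the third bound for $b_j-M_0^{-1}\la A_jg,\dot g\ra$, assuming $\lambda_j\le2\lambda_i/\eta$. By \eqref{geq}, \eqref{speed} and \eqref{vir3},
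\[
\tfrac d{dt}\la A_jg,\dot g\ra=-\la q_j'\cdot A_jP_j,\dot g\ra-\la A_jg,\cL g\ra+\la A_jg,R\ra+o(\bep^2/\lambda).
\]
Let $\mathcal R(U,g)$ be the primitive of $R$ in $g$ vanishing at $g=0$. Then $|\mathcal R|\lesssim|g|^3$ and $R\nabla g=\nabla\mathcal R-(R-g^2)\nabla U$. Since $|\nabla U|\lesssim U/\lambda$, integration by parts and \eqref{Rg} give $\la A_jg,R\ra=O_\eta(\Xi^3/\lambda)$.

We subtract this identity from the first component of \eqref{peq}. As $\partial_qP_j^0=\partial_\lambda P_j$, the terms containing $q_j'$ add up to $O(\eta\bep^2/\lambda)$ by \eqref{vir1}. By \eqref{vir2} and $\lambda_j^{-1}\la Y_j,g\ra=\alpha_j^-(\bs g)/2\nu=o(\bep)$, we have $\la P_j^0,g^2\ra+\la A_jg,\cL g\ra\ge-C\eta\bep^2/\lambda$. This proves the third bound.
\end{proof}

\begin{lemma}\label{mono}
Near $T_-$ we have $\bep\lesssim\ep$ and $\int_{T_-}^t\ep^{n+1}\lambda^{-1}\lesssim\ep(t)^n$ for $n=1,2$. Moreover,
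\begin{equation}\label{sat}
b_j\ge-o(\ep),\qquad b_1^2+b_2^2=(\kappa^2+o(1))\ep^2,\qquad\|\nabla g\|_{L^2}+\|\dot g-b_1P_1^0-b_2P_2^0\|_{L^2}=o(\ep).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1} (Riccati inequality). Let $\mathsf n$ be the unit vector in the direction of $(\xi_1^{-1},\xi_2^{-1})$. Set $\mathsf u:=(\beta_1,\beta_2)/\kappa e$ and $\mathsf r:=\mathsf n\cdot\mathsf u$, and change time by $ds=\kappa e(\xi_1^{-2}+\xi_2^{-2})^{1/2}dt$. As long as $e\ge\overline e/2$, \eqref{bb} and Lemma~\ref{corr} give $|\mathsf u|\le1+o(1)$ and
\[
\frac{d\log e}{ds}=\mathsf r+O(\eta),\qquad\frac{d\mathsf r}{ds}\ge1-\mathsf n_1^2\mathsf u_1^2-\mathsf n_2^2\mathsf u_2^2-C|\mathsf r|-C\eta .
\]
For the second bound, write $\mathsf r=(\beta_1/\xi_1+\beta_2/\xi_2)/(ds/dt)$ and note that $\log(ds/dt)$ has a bounded $s$-derivative. We have
\[
\mathsf n_1^2\mathsf u_1^2+\mathsf n_2^2\mathsf u_2^2=\mathsf r^2-2\mathsf n_1\mathsf n_2\mathsf u_1\mathsf u_2\le\mathsf r^2+\tfrac12+o(1).
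\]
So there is a small absolute constant $r_0$ such that $d\mathsf r/ds\ge\frac14$ when $|\mathsf r|\le r_0$, provided $\eta\ll r_0$.

Since $e>0$ and $e\to0$, there are times $t_n\to T_-$ with $e(t_n)=\overline e(t_n)$. At these times $e'\ge0$, so $\mathsf r\ge-C\eta$. Starting from $t_n$, the function $\mathsf r$ exceeds $r_0$ after an $s$-time at most $8r_0$, and then stays above $r_0$. During the first phase $e$ decreases at most by a factor $1-C\eta$, and afterwards it increases. Thus the condition $e\ge\overline e/2$ persists. The $s$-time from $t_n$ to a fixed time tends to infinity, because $e(t_n)\to0$. Therefore $e'/e\gtrsim\ep/\lambda$ near $T_-$, which proves the first two claims.

\textbf{Step 2} (Saturation of the energy). Now let $\eta$ be arbitrarily small. Write $\beta_j'=\kappa^2e^2/\xi_j+d_j-C\eta\ep^2/\lambda$ with $d_j\ge0$. Integrating from $T_-$ gives $\beta_j\ge-C\eta\ep$ and $\int_{T_-}^td_j\lesssim\ep(t)$. Hence
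\[
(\kappa^2e^2-\beta_1^2-\beta_2^2)'=-2\beta_1d_1-2\beta_2d_2+O(\eta\ep^3/\lambda)\le C\eta\big(\ep d_1+\ep d_2+\ep^3/\lambda\big),
\]
and so $\kappa^2e^2-\beta_1^2-\beta_2^2\le C\eta\ep^2$. Since $\eta$ is arbitrary, \eqref{bb} gives the first two statements in \eqref{sat}. The third follows from \eqref{en}.
\end{proof}

\subsection{Limits of the parameters}
Fix $\gamma_0\in(0,\frac14)$ with $4\gamma_0\kappa<\nu$. We set
\[
(k,\gamma):=(1,\gamma_0)\ \text{ in type I},\qquad(k,\gamma):=(2,\tfrac32)\ \text{ in type II}.
\]
Thus $k$ will be the number of concentrating bubbles.

\begin{proposition}\label{reg}
We have $T_-=-\infty$ and $y_j\to z_j\in\bR^6$. After relabeling, one of the following holds.
\begin{itemize}
\item[(I)] $\lambda_2\to\mu>0$, $\lambda_1'/\lambda_1\to\kappa_*$, $b_2=o(\ep)$ and $|a_2|\le\lambda_1^{3\gamma}$ near $-\infty$.
\item[(II)] $d=|z_1-z_2|>0$, $|t|\lambda_j\to d^2/6\sqrt{10}$ and $t^2\lambda_j'\to d^2/6\sqrt{10}$ for $j=1,2$.
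\end{itemize}
In both cases, for $j\le k$ we have $\lambda_j'=(1+o(1))b_j$, $y_j-z_j=o(\lambda_1)$, and $|a_j|\le\lambda_1^{1.99k}$ near $-\infty$.
\end{proposition}
\begin{proof}
By \eqref{speed} and \eqref{sat}, $\lambda_j'=b_j+o(\ep)$ and $y_j'=o(\ep)$. So $\varsigma:=\lambda_1+\lambda_2$ satisfies $\varsigma'\sim\ep$. Hence $\ep$ is integrable near $T_-$, all the parameters converge, and $y_j-z_j=o(\varsigma-\lim\varsigma)$.

Suppose that $\lambda_1=o(\lambda_2)$. Then $|b_2|\lesssim\int\ep^2/\lambda_2=o(\ep)$, so $\lambda_1'=(\kappa+o(1))\ep$ and $\lambda_2'=o(\lambda_1')$. This is incompatible with $\lambda_2\to0$. Thus $\lambda_2\to\mu>0$ and $\kappa\ep=(\kappa_*+o(1))\lambda_1$, which gives the law in (I) and forces $T_-=-\infty$.

Since $\ep\to0$, this case occurs, after relabeling, if $\lim\varsigma>0$. It would also occur if $\lim\varsigma=0$ and $z_1=z_2$, because then $|y_1-y_2|=o(\varsigma)$. So the only remaining case is $\varsigma\to0$ and $d>0$. Then $\ep=(24d^{-2}+o(1))\lambda_1\lambda_2$. By \eqref{peq}, \eqref{sat} and \eqref{chr},
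\[
b_j'=(1+o(1))\Omega\lambda_i,\qquad\Omega:=720d^{-4}\lambda_1\lambda_2 .
\]
The function $Q:=(\lambda_1-\lambda_2)^2+(b_1-b_2)^2/\Omega$ tends to $0$. Using $\lambda_j'\ge-o(\ep)$, we find
\[
Q'=o(\ep\varsigma)-\frac{(b_1-b_2)^2}\Omega\Big(\frac{\lambda_1'}{\lambda_1}+\frac{\lambda_2'}{\lambda_2}\Big)\le o(\varsigma\varsigma').
\]
So $Q=o(\varsigma^2)$, that is $\lambda_1/\lambda_2\to1$ and $b_1-b_2=o(\ep)$. Then \eqref{sat} gives $\lambda_j'=(6\sqrt{10}\,d^{-2}+o(1))\lambda_j^2$, which yields $T_-=-\infty$ and (II).

It remains to bound $a_j$. Let $w$ be the claimed bound. In each case $\ep^2=o(w)$ and $\lambda_jw'/w\le\frac34\nu+o(1)$. By \eqref{speed},
\begin{equation}\label{exp}
|c_j|\ge w\quad\Longrightarrow\quad\frac d{dt}\log\frac{|c_j|}w\ge\frac\nu{8\lambda_j}.
\end{equation}
If $|c_j|\ge w$ held along a sequence $t_n\to-\infty$, then $|c_j|/w$ would be infinite at a fixed time.
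\end{proof}

\section{Control of the error term}\label{s4}
\subsection{Refined decomposition}
We fix the type and the points $z_1,z_2$, and in type I we rescale so that $\mu=1$. Constants may depend on these data. From now on the indices $j\le k$ are frozen, and in type I the index $2$ is free. In type I we also redefine $p_2:=0$. We set
\[
\lambda:=\lambda_1,\qquad\sigma:=\lambda^{k-1},\qquad\bs h:=\bs g-\sum_{j\le k}(0,p_j\cdot P_j),\qquad n_j:=q_j'-p_j,
\]
and, for $j\le k$, $F_j:=M^{-1}\la P_j,G\ra$ and $r_j:=p_j'-F_j$.

We consider solutions on $[T',T]$ or $(-\infty,T]$. Now $o(1)$ denotes a quantity which tends to $0$ as $T\to-\infty$, uniformly over the times and solutions under consideration, and $|T|$ is always large. We call a solution \emph{admissible} if, for $j\le k$,
\[
\lambda_j\sim\lambda=o(1),\qquad b_j\sim\lambda^k,\qquad|y_j-z_j|=o(1),\qquad\|\bs h\|_\cE+|p_j-(b_j,0)|=o(\lambda^k),
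\]
and if in type I we also have $|q_2-(1,z_2)|+|a_2|=o(1)$. Then $\ep\sim\lambda^k$ and $\sigma\sim\ep/\lambda$.

Every pure two-bubble is admissible near $-\infty$. Indeed, by Proposition~\ref{reg} and the Lipschitz dependence in \eqref{dec}, freezing changes $\bs g$ and the normalized parameters only by $O(\lambda^{1.99k})$. For the same reason,
\begin{equation}\label{cb}
|c_j|\lesssim\lambda^{1.99k}\quad(j\le k),\qquad|c_2|\lesssim\lambda^{3\gamma}\quad\text{(type I)}.
\end{equation}

Equation \eqref{geq} becomes
\begin{equation}\label{heq}
\partial_t\bs h=(\dot h,-\cL h+S+R)-\bs B(n,m_2,r),
\end{equation}
where $m_2=0$ in type II and
\begin{gather*}
S:=G-\sum_{j\le k}\big(F_j\cdot P_j+(p_j\cdot\partial_q)^2W_j\big),\\
\bs B(n,m,r):=\sum_{j=1}^2n_j\cdot\partial_q\bs V_j+\frac m{\lambda_2}\partial_a\bs V_2+\sum_{j\le k}\big(0,\ r_j\cdot P_j+(n_j\cdot\partial_q)(p_j\cdot\partial_q)W_j\big).
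\end{gather*}
By \eqref{idw} and \eqref{chr}, for $j\le k$,
\begin{equation}\label{req}
Mr_j=\la(q_j'\cdot\partial_q)P_j,\dot h+p_i\cdot P_i\ra+\la P_j,R+2V_ih-\pa_i\dot V_i\ra,\qquad\la P_j,\dot h\ra=-\la P_j,p_i\cdot P_i\ra .
\end{equation}
Substituting $q_j'=p_j+n_j$ in \eqref{idZ}, and in \eqref{ida} for the free index, and using \eqref{req}, we get
\begin{equation}\label{nb}
|n_1|+|n_2|+|m_2|+\sigma^{-1}\sum_{j\le k}|r_j|\lesssim\|\bs h\|_\cE+\ep^2 .
\end{equation}
In particular $\lambda'\sim\sigma\lambda$ and $|p_j'|\lesssim\sigma\ep$. By \eqref{prod},
\begin{equation}\label{Sb}
|S|+\sigma^{-1}|\partial_tS|\lesssim\ep^2(\rho_1^{-4}+\rho_2^{-4}).
\end{equation}

Call a time interval $K$ \emph{short} if its length is at most $\inf_K\lambda$. On a short interval, all powers of $\lambda$ are essentially constant. Since $\|Uh\|_{L^2}\lesssim\lambda^{-1}\|\nabla h\|_{L^2}$ and $\|R\|_{L^2}\lesssim\|h\|_{L^4}^2$, \eqref{str} and a continuity argument give
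\begin{equation}\label{loc}
\|h\|_{L^2(K;L^4)}\lesssim\sup_K\|\bs h\|_\cE+\ep^2 .
\end{equation}

\subsection{Energy estimates via a mixed energy-virial functional}
\begin{proposition}\label{lin}
Consider the parameters of an admissible solution. Let $w=w(\lambda)>0$ satisfy $\frac12\le\frac{d\log w}{d\log\lambda}\le5$. Let $\bs v$ be continuous in $\cE$, with $X:=\|\bs v\|_\cE$, and suppose that
\[
\partial_t\bs v=(\dot v,-\cL v+\Sigma)-\bs B(\mathsf n,\mathsf m,\mathsf r)+\bs F,
\]
where $\mathsf m=0$ in type II. Assume that:
\begin{itemize}
\item[(a)] $|\mathsf n|+|\mathsf m|+\sigma^{-1}|\mathsf r|\lesssim X+w$;
\item[(b)] $\lambda_j^{-1}|\la Z_j,v\ra|+|\alpha_j^+(\bs v)|\lesssim w$ for $j=1,2$, and $|\la P_j,\dot v\ra|\lesssim w$ for $j\le k$;
\item[(c)] $\|\Sigma\|_{L^{3/2}}+\lambda\|\Sigma\|_{L^2}+\sigma^{-1}\|\partial_t\Sigma\|_{L^{3/2}}+\sigma^{-1}\sum_{j\le k}|\la\Sigma,P_j\ra|\lesssim w$;
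\item[(d)] $\|\bs F\|_{L^1(K;\cE)}\lesssim\ep w$ on every short interval $K$.
\end{itemize}
On $[T',T]$, assume also that $X(T')\lesssim w(T')$. On $(-\infty,T]$, assume instead that $X/w$ is bounded. Then $X\lesssim w$, with a constant independent of $w$, $T'$, $T$ and of the a priori bound on $X/w$.
\end{proposition}
\begin{proof}
Let $X_*:=\sup X/w$. Since $\sigma\,dt\sim d\lambda/\lambda$, we have $\int^t\sigma w^n\lesssim w(t)^n$ for $n=1,2$. Splitting into short intervals, (d) gives $\int^t\|\bs F\|_\cE\,w^{n-1}\lesssim w(t)^n$.

\textbf{Step 1} (Stable modes). We differentiate $\alpha_j^-(\bs v)$ as in \eqref{ida}. For $j\le k$ we use $\la Y_j,P_j\ra=0$. For the free index we use $\alpha_2^-(\lambda_2\partial_q\bs V_2)=O(a_2)$ and $\alpha_2^-(\partial_a\bs V_2)=O(a_2)$. With Lemma~\ref{int}, (a) and (c), we find in both cases
\[
\lambda_j\tfrac d{dt}\alpha_j^-(\bs v)=-\nu\alpha_j^-(\bs v)+o(1)X+O(w+\lambda_j\|\bs F\|_\cE).
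\]
As $w$ is increasing, integration forward in time yields
\begin{equation}\label{am}
\mathsf a:=|\alpha_1^-(\bs v)|+|\alpha_2^-(\bs v)|\lesssim(1+o(1)X_*)w .
\end{equation}

\textbf{Step 2} (The functional). Fix a small $\eta$ and set
\[
H:=\tfrac12\|\dot v\|_{L^2}^2+\tfrac12\la\cL v,v\ra+\sum_{j\le k}b_j\la A_jv,\dot v\ra-\la\Sigma,v\ra .
\]
By Lemma~\ref{coer}, (b) and (c), we have $X^2\lesssim H+w^2+\mathsf a^2$, with a constant independent of $\eta$ once $|T|$ is large. Also $|H|\lesssim X^2+w^2$. We claim that
\begin{equation}\label{Hp}
H'\le C\eta\sigma X^2+C_\eta\sigma(w+\mathsf a)(X+w)+C\|\bs F\|_\cE(X+w).
\end{equation}
We list the terms of $H'$.

\emph{Potential terms.} We have $\partial_tU=\sum_{j\le k}b_jP_j^0+o(\sigma)$ in $L^3$. So the derivative of $\cL$ contributes $-\sum_{j\le k}b_j\la P_j^0,v^2\ra+o(\sigma)X^2$, while the virial terms contribute $-\sum_{j\le k}b_j\la A_jv,\cL v\ra$. Since $b_j>0$, \eqref{vir2} bounds the sum by $C\sigma(\eta X^2+(w+\mathsf a)^2)$.

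\emph{Terms with $\mathsf n_j$, $j\le k$.} The main contribution is $-b_j\mathsf n_j\cdot\la\partial_\lambda P_j+A_jP_j,\dot v\ra$, which is $O(\eta\sigma|\mathsf n|X)$ by \eqref{vir1}. The term $\mathsf n_j\cdot\la\cL P_j,v\ra=-2\mathsf n_j\cdot\la V_iP_j,v\ra$ is $o(\sigma)|\mathsf n|X$ by Lemma~\ref{int}. The same bound holds for the terms containing $p_j-(b_j,0)$.

\emph{Terms with $\mathsf r_j$.} By (a) and (b), $|\mathsf r_j\cdot\la P_j,\dot v\ra|\lesssim\sigma(X+w)w$.

\emph{The free bubble.} In type I we have $\sigma=1$ and
\[
\la\cL\partial_qV_2,v\ra+\la\partial_q\dot V_2,\dot v\ra=o(1)X,\qquad\la\cL\partial_aV_2,v\ra+\la\partial_a\dot V_2,\dot v\ra=-\nu\alpha_2^-(\bs v)+o(1)X .
\]
These are multiplied by quantities which are $O(X+w)$.

\emph{Terms with $\Sigma$.} The two terms $\la\Sigma,\dot v\ra$ cancel. There remain $\la\partial_t\Sigma,v\ra$, $b_j\la A_jv,\Sigma\ra$, and the pairing of $\Sigma$ with the first component of $\bs B$. By (a) and (c), they are $O_\eta(\sigma w(X+w))$.

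\emph{Other terms.} Those containing $\bs F$ give the last term of \eqref{Hp}. The rest come from the virial correction: they contain $b_j'$, or $\partial_tA_j$, or the second component of $\bs B$, or are covered by \eqref{vir3}. They are $O_\eta(\ep\sigma X(X+w))$.

This proves \eqref{Hp}. We integrate it from $T'$, or from $-\infty$, where $H\to0$. Using \eqref{am}, we obtain
\[
X_*^2\le(C\eta+o(1))X_*^2+C_\eta(1+X_*).
\]
It remains to choose $\eta$ small and then $|T|$ large.
\end{proof}

\begin{lemma}\label{sharp}
Let $\bs u$ be admissible, with $|c_j|\lesssim\lambda^{1.95k}$ for $j\le k$. On a finite interval, assume also that $\|\bs h(T')\|_\cE\lesssim\lambda(T')^{1.95k}$. Then $\|\bs h\|_\cE\lesssim\lambda^{1.95k}$.
\end{lemma}
\begin{proof}
Take $\bs v=\bs h$, $\Sigma=\chi(\lambda x)S$ and $\bs F=(0,R+S-\Sigma)$. For $\tau\in(0,1)$ let $w_\tau:=\lambda^k(\lambda+\tau)^{0.95k}$. By admissibility, $X_*:=\sup\|\bs h\|_\cE/w_\tau$ is finite. We use the weight $w=(1+o(1)X_*)w_\tau$.

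Hypothesis (a) is \eqref{nb}. Hypothesis (b) follows from \eqref{req} and $\alpha_j^+(\bs h)=\alpha_j^+(\bs g)+O(\ep^2)$. By \eqref{Sb}, the first three terms in (c) are $O(\ep^2\Lg)$, and $\|S-\Sigma\|_{L^2}\lesssim\lambda\ep^2\lesssim\sigma\ep^2$. By \eqref{chr} and the definition of $F_j$, the only contribution to $\la S,P_j\ra$ comes from the $i$-th term of the sum defining $S$, and it is $O(\sigma\ep^2)$. This gives (c). Finally, \eqref{loc} gives $\|R\|_{L^1(K;L^2)}=o(\ep)(\sup_K\|\bs h\|_\cE+\ep^2)$, hence (d).

Proposition~\ref{lin} gives $X_*\lesssim1+o(1)X_*$, uniformly in $\tau$. We let $\tau\to0$.
\end{proof}

\subsection{The reduced system}
Set $\zeta:=\lambda^{1.9k}$. A \emph{state} is an admissible value of $(q_1,q_2,(p_j)_{j\le k},a_2,\bs h)$ with $\|\bs h\|_\cE\lesssim\zeta$. For two states, $\delta$ denotes the difference of corresponding quantities. We only compare states for which
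\[
D:=\sum_{j=1}^2\frac{|\delta q_j|}{\lambda_j}+\sum_{j\le k}\frac{|\delta p_j|}\ep+|\delta a_2|
\]
is small. Let $Q$ be a function of the state with $|Q|\lesssim B$. We write
\[
Q=O_0(B)\ \text{ if }\ |\delta Q|\lesssim BD,\qquad Q=O_1(B)\ \text{ if }\ |\delta Q|\lesssim B\big(D+\|\delta\bs h\|_\cE/\zeta\big).
\]
These classes behave as expected under sums and products. The pointwise bounds on the profiles are stable under $\lambda_j\partial_{q_j}$ and $\partial_a$. Hence a term estimated by \eqref{ptw}, \eqref{prod} and H\"older's inequality is in the class $O_0$ if it does not contain $\bs h$, and in the class $O_1$ if it is multilinear in $\bs h$.

The only other term is $R$. We have $|\partial_gR|\lesssim|g|$, $|\partial_UR|\lesssim|g|\mathbf 1_{|g|>U}$ and $|\delta U|\lesssim DU$. Marking the second state with a tilde, we get
\begin{equation}\label{dR}
|\delta R|\lesssim(|h|+|\tilde h|)|\delta h|+D(h^2+\tilde h^2),
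\end{equation}
so $R=O_1(\zeta^2)$ in $L^{3/2}$. Thus \eqref{idZ}, \eqref{ida} and \eqref{req} give, for $j\le k$,
\begin{equation}\label{cl}
n_1,\ n_2,\ m_2=O_1(\zeta),\qquad r_j=O_1(\sigma\zeta),\qquad\lambda_jc_j'-\nu c_j=O_0(\ep^2)+O_1(\ep\zeta).
\end{equation}
In the last formula, the $O_0$ terms are $\lambda_j\la Y_j,G\ra$, the terms quadratic in $p_j$, and the pairing of $Y_j$ with $p_i\cdot P_i$.

The bounds on $n_j$ and $r_j$ are too weak for uniqueness, so we correct the parameters. For $j\le k$, with $\chi_j:=\chi(\cdot-z_j)$, let
\[
q_j^\sharp:=q_j+M^{-1}\la\chi_jP_j,h\ra,\qquad p_j^\sharp:=p_j-M^{-1}\la\chi_j(p_j\cdot\partial_q)P_j,h\ra .
\]

\begin{lemma}\label{red}
For $j\le k$, both $(q_j^\sharp-q_j)/\lambda$ and $(p_j^\sharp-p_j)/\ep$ are $O_1(\zeta\Lg)$. Moreover, both
\[
\frac{(q_j^\sharp)'-p_j^\sharp}\ep\qquad\text{and}\qquad\frac{(p_j^\sharp)'-F_j}{\sigma\ep}
\]
are of the form $O_0(\ep)+O_1(\ep^{1.3})$.
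\end{lemma}
\begin{proof}
Let $\psi$ be a component of $P_j$ or $\lambda_j\partial_qP_j$. Then $\|\chi_j\psi\|_{L^{3/2}}\lesssim\lambda\Lg$, which gives the first claim. Also $\|(1-\chi_j)\psi\|_{L^2}\lesssim\lambda$. By \eqref{heq}, \eqref{cl}, Lemma~\ref{int} and $\ep\lesssim\lambda$,
\begin{equation}\label{psi}
\tfrac d{dt}\la\chi_j\psi,h\ra=\la\psi,\dot h\ra-\la\psi,n_j\cdot P_j\ra+O_1(\lambda\zeta\Lg).
\end{equation}
For $\psi=P_j$, the second term equals $-Mn_j$ and cancels the term $n_j$ in $q_j'$. The first term is $O_0(\ep^2)$ by \eqref{req}. So $(q_j^\sharp)'=p_j+O_0(\ep^2)+O_1(\lambda\zeta\Lg)$.

For $\psi=\lambda_j\partial_qP_j$, the second term of \eqref{psi} vanishes by \eqref{chr}. As $(p_j/\lambda_j)'=O_1(\sigma^2)$, we get
\[
\tfrac d{dt}\la\chi_j(p_j\cdot\partial_q)P_j,h\ra=\la(p_j\cdot\partial_q)P_j,\dot h\ra+O_1(\sigma\lambda\zeta\Lg).
\]
On the other hand, \eqref{req} gives
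\[
Mr_j=\la(p_j\cdot\partial_q)P_j,\dot h\ra+O_0(\sigma\ep^2)+O_1\big(\zeta^2/\lambda+\sigma\ep\zeta\Lg\big).
\]
The terms linear in $\dot h$ cancel. We conclude using $\lambda\lesssim\ep^{1/2}$ and $\zeta\sim\ep^{1.9}$.
\end{proof}

Let $q^*$ be a model trajectory with the given data. Let $\lambda_*$ be the scale of $q_1^*$, and set $s:=\log\lambda_*$ and
\[
\Theta:=\Big(\frac{q_j^\sharp-q_j^*}{\lambda_*},\ \frac{p_j^\sharp-(q_j^*)'}{\lambda_*'}\Big)_{j\le k}.
\]
Note that $\lambda_*\lambda_*''=k(\lambda_*')^2$. We compute $F_j$ from Lemma~\ref{int}. In type I,
\begin{equation}\label{F1}
F_1=\big(\kappa^2\lambda_1W_2(y_1),0\big)+O_0(\lambda^2)+a_2O_0(\lambda).
\end{equation}
In type II, with a factor $1+O_0(\lambda^2)$ in each of the two components,
\[
F_j=\Big(\frac{720\,\lambda_j\lambda_i^2}{|y_1-y_2|^4},\ \frac{240\cdot24^2\,\lambda_1^2\lambda_2^2\,(y_i-y_j)}{|y_1-y_2|^6}\Big).
\]
The constants in the model trajectories are chosen so that $(q_j^*)''$ equals the main term of $F_j$, evaluated at the scales of $q^*$ and at $y_j=z_j$. So, when $\Theta$ is small, Lemma~\ref{red} gives
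\begin{equation}\label{ode}
\frac{d\Theta}{ds}=\mathsf M\Theta+\mathsf e .
\end{equation}
The constant matrix $\mathsf M$ acts on each translation component and its velocity by $\left(\begin{smallmatrix}-1&1\\0&-k\end{smallmatrix}\right)$. In type I, it acts on the scale and its velocity by $\left(\begin{smallmatrix}-1&1\\1&-1\end{smallmatrix}\right)$, with eigenvalues $0$ and $-2$. In type II, it acts on the sum and on the difference of the two scale components by
\[
\begin{pmatrix}-1&1\\6&-2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}-1&1\\-2&-2\end{pmatrix},
\]
with eigenvalues $1,-4$ and $(-3\pm i\sqrt7)/2$. Hence $\|e^{s\mathsf M}\|\lesssim e^{(k-1)s}$ for $s\ge0$, and we note that $\gamma>k-1$. The error satisfies
\begin{equation}\label{eb}
|\mathsf e|\lesssim\lambda+|q_2-q_2^*|+|a_2|\quad\text{(type I)},\qquad|\mathsf e|\lesssim|\Theta|^2+\lambda^2\quad\text{(type II)}.
\end{equation}
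Set $N:=D+\ep\|\delta\bs h\|_\cE/\zeta$. The variation of a term $O_1(\ep^{1.3})$ is $O(\ep^{0.3}N)$. So, for two states with $\Theta=o(1)$ at the same time,
\begin{equation}\label{de}
|\delta\mathsf e|\le o(1)N+C(|\delta q_2|+|\delta a_2|),
\end{equation}
where the last term is present only in type I.

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{sign}, Proposition~\ref{reg}, \eqref{cb} and Lemma~\ref{sharp}, we know that the signs agree, $T_-=-\infty$ and $\|\bs h\|_\cE\lesssim\lambda^{1.95k}$.

In type I, \eqref{cl} gives $|q_2-(1,z_2)|\lesssim\zeta$. Let $\xi$ and $\pi$ be the scale components of $q_1^\sharp$ and $p_1^\sharp$. By Lemma~\ref{red}, \eqref{F1} and \eqref{cb},
\[
\xi'=\pi+O(\lambda^{1+2\gamma}),\qquad\pi'=\kappa_*^2\xi+O(\lambda^{1+2\gamma}).
\]
Integrating from $-\infty$, we get $\pi-\kappa_*\xi=O(\lambda^{1+2\gamma})$, and so $\xi'/\xi=\kappa_*+O(\lambda^{2\gamma})$. Thus $\xi e^{-\kappa_*t}$ has a limit $\ell>0$. For the corresponding $q^*$ we have $\Theta\to0$, and \eqref{ode} gives $\Theta=O(\lambda^{2\gamma})$.

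In type II, take first $t_0=0$. Then $\Theta\to0$ by Proposition~\ref{reg} and admissibility. The matrix $\mathsf M$ is hyperbolic, and its only unstable eigenvalue is $1$, which is simple. By \eqref{ode}, \eqref{eb} and variation of constants, we get first $\Theta=O(e^{0.95s})$ and then $\Theta=e^s\Theta_0+O(e^{1.9s})$ with $\mathsf M\Theta_0=\Theta_0$. Changing $t_0$ adds to $\Theta_0$ an arbitrary element of this eigenspace, up to an error $O(e^{2s})$ in $\Theta$. We choose $t_0$ so that $\Theta_0=0$.

In both cases we have proved
\begin{equation}\label{fin}
\|\bs h\|_\cE\lesssim\lambda_*^{1.95k},\qquad|\Theta|\lesssim\lambda_*^{1.25\gamma},\qquad|q_2-q_2^*|\lesssim\lambda_*^{1.9}\ \text{ (type I)}.
\end{equation}
Together with \eqref{cb}, this shows that the left side of \eqref{Mdef} is $O(\lambda_*^\gamma)$. Finally, if \eqref{Mdef} holds for two model trajectories, then after relabeling their difference is $o(\lambda_j^*/|t|)$, so they coincide.
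\end{proof}

\section{Existence and uniqueness}\label{s5}
\subsection{Bootstrap, shooting and passing to a limit}
Fix $q^*$, with $\mu=1$ in type I. Let $w_j:=\lambda_*^{1.95k}$ for $j\le k$, and $w_2:=\lambda_*^{2\gamma}$ in type I. Consider the conditions
\begin{gather}
\|\bs h\|_\cE\le\lambda_*^{1.9k},\qquad\frac{|q_j-q_j^*|}{\lambda_*}+\frac{|p_j-(q_j^*)'|}{\lambda_*'}\le\lambda_*^\gamma\ \ (j\le k),\qquad|q_2-q_2^*|\le\lambda_*\ \ \text{(type I)},\label{B1}\\
|c_1|\le w_1,\qquad|c_2|\le w_2 .\label{B2}
\end{gather}
They imply admissibility, uniformly in the solution. By \eqref{speed}, they also imply \eqref{exp} with $w=w_j$, for both $j$. Let $\Gamma_T$ be the set of solutions which satisfy \eqref{B1} and \eqref{B2} on $(-\infty,T]$, with $c(T)=(c_1(T),c_2(T))$ in the open rectangle
\[
\mathcal R_T:=\{c\in\bR^2:|c_1|<w_1(T),\ |c_2|<w_2(T)\}.
\]

\begin{proposition}\label{ex}
If $|T|$ is large, then for every $c\in\mathcal R_T$ there is $\bs u\in\Gamma_T$ with $c(T)=c$.
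\end{proposition}
\begin{proof}
\textbf{Step 1} (Initial data). Let $T'<T$ and let $c'$ belong to the closure of $\mathcal R_{T'}$. At time $T'$ take $q_j=q_j^*$, and $a_2=c_2'$ in type I. Take
\[
\bs g=\sum_{j\le k}\big(0,(q_j^*)'\cdot P_j\big)+\bs g_0,
\]
where $\bs g_0$ is a linear combination of the sixteen vectors $\lambda_j\partial_q\bs V_j$, $\partial_a\bs V_j$. We choose it so that \eqref{dec} holds and $c(T')=c'$. This linear system is uniformly invertible, as we saw after \eqref{dec}. So $\bs g_0$ is continuous in $c'$, and $\|\bs g_0\|_\cE\lesssim\lambda_*^{1.95k}$. It follows that $\|\bs h(T')\|_\cE\lesssim\lambda_*^{1.95k}$ and $|\Theta(T')|\lesssim\lambda_*^{0.95k}$.

\textbf{Step 2} (Bootstrap). As long as \eqref{B1} and \eqref{B2} hold, \eqref{loc} shows that the solution can be continued. Lemma~\ref{sharp} gives the first bound in \eqref{fin}, and \eqref{cl} gives the third. The second follows from \eqref{ode}, \eqref{eb} and the bound on $e^{s\mathsf M}$. The constants do not depend on $T'$. Hence \eqref{B1} holds with strict inequalities if $|T|$ is large.

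\textbf{Step 3} (Shooting). Let $\tau(c')$ be the first time at which equality occurs in \eqref{B2}, and let $\tau(c')=T$ if there is no such time before $T$. By \eqref{exp}, the exit is transversal, so $\tau$ is continuous. The map
\[
c'\mapsto(c_1/w_1,c_2/w_2)(\tau(c'))\in[-1,1]^2
\]
is therefore continuous. On the boundary of $\mathcal R_{T'}$ it is the affine identification with the boundary of the square. By Brouwer's theorem it is onto. A preimage of the interior point $(c_1/w_1(T),c_2/w_2(T))$ has $\tau(c')=T$. It gives a solution satisfying \eqref{B1} and \eqref{B2} on $[T',T]$, with $c(T)=c$.

\textbf{Step 4} (Limit). Let $T'=T_n\to-\infty$. On each compact interval, the solutions $\bs u_n$ are bounded in $L^\infty\cE$, the functions $u_n$ are bounded in $L^2L^4$ by \eqref{loc}, and the parameters are equicontinuous. Along a subsequence, the parameters converge locally uniformly, $\bs u_n(t)\rightharpoonup\bs u(t)$ for each $t$, and $u_n\to u$ in $L^2_{\rm loc}$. So $u$ solves \eqref{nlw} in the sense of distributions, with $f(u)\in L^1_{\rm loc}L^2$. By \eqref{str}, $\bs u$ is a solution. The conditions \eqref{dec}, \eqref{B1}, \eqref{B2} and $c(T)=c$ pass to the weak limit.
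\end{proof}

\subsection{Comparison of two solutions}
\begin{proposition}\label{un}
If $|T|$ is large and $\bs u,\tilde{\bs u}\in\Gamma_T$, then $\|\bs u(T)-\tilde{\bs u}(T)\|_\cE\le C_T|c(T)-\tilde c(T)|$.
\end{proposition}
\begin{proof}
We compare the two states at equal times. Write $[\phi]:=\sup_{t\le T}|\phi|/\lambda^\gamma$ and $\Upsilon:=|\delta c(T)|$. By \eqref{B1} and \eqref{B2}, $[N]$ is finite. Let $w_0:=\lambda^{\gamma+0.9k}\sim\lambda^\gamma\zeta/\ep$. Then
\[
\|\delta\bs h\|_\cE\lesssim[N]w_0,\qquad\zeta D\lesssim\ep[D]w_0 .
\]

\textbf{Step 1} (Unstable modes and the free bubble). For $j\le k$, \eqref{cl} gives
\[
\lambda_j\,\delta c_j'=\nu\,\delta c_j+O(\zeta D+\ep\|\delta\bs h\|_\cE)=\nu\,\delta c_j+O(\ep[N]w_0).
\]
The weight $\ep w_0$ grows at the rate $O(\sigma)=o(1/\lambda)$. Integrating backward from $T$, we get
\begin{equation}\label{dc}
|\delta c_j|\le(o(1)[N]+C_T\Upsilon)w_0 .
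\end{equation}
In type I, we have $|\delta q_2'|+|\delta m_2|\lesssim[N]w_0$ and $\delta q_2\to0$ at $-\infty$. Hence $[\delta q_2]=o(1)[N]$, and
\[
\lambda_2\,\delta a_2'=\nu\,\delta a_2+o(1)[N]\lambda^\gamma .
\]
Since $\gamma\kappa_*<\nu/4$, integration backward from $T$ gives $[\delta a_2]\le o(1)[N]+C_T\Upsilon$.

\textbf{Step 2} (The concentrating bubbles). We subtract the two equations \eqref{ode}. Since $\delta\Theta=O(e^{\gamma s})$ and $\gamma>k-1$, we can integrate from $s=-\infty$ with no boundary term. By \eqref{de} and Step 1, $[\delta\Theta]\le o(1)[N]+C_T\Upsilon$. By Lemma~\ref{red}, replacing $(q^\sharp,p^\sharp)$ by $(q,p)$ costs only $o(1)N$. Therefore
\begin{equation}\label{dD}
[D]\le o(1)[N]+C_T\Upsilon .
\end{equation}

\textbf{Step 3} (The remainder). By \eqref{heq}, $\bs v:=\delta\bs h$ solves the equation of Proposition~\ref{lin} for the parameters of $\bs u$, with $\Sigma=0$, $(\mathsf n,\mathsf m,\mathsf r)=(\delta n,\delta m_2,\delta r)$ and
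\[
\bs F=(0,\ \delta S+2\tilde h\,\delta U+\delta R)-(\bs B-\tilde{\bs B})(\tilde n,\tilde m_2,\tilde r).
\]
We have $\|\delta S\|_{L^2}\lesssim\ep^2D/\lambda$ and $\|\delta U\|_{L^6}\lesssim D/\lambda$. With \eqref{cl}, this gives $\|\bs F-(0,\delta R)\|_\cE\lesssim\zeta D/\lambda$. On a short interval $K$, \eqref{dR} and \eqref{loc} give
\[
\|\delta R\|_{L^1(K;L^2)}\lesssim\zeta\|v\|_{L^2(K;L^4)}+\zeta^2\sup_KD .
\]
By \eqref{str}, it follows that $\|v\|_{L^2(K;L^4)}\lesssim\sup_K(\|\bs v\|_\cE+\zeta D)$. Hence
\[
\|\bs F\|_{L^1(K;\cE)}\lesssim\zeta\sup_K(D+\|\bs v\|_\cE)\lesssim\ep([D]+o(1)[N])w_0 .
\]
So (d) holds for the weight $w=([D]+o(1)[N]+C_T\Upsilon)w_0$. Hypothesis (a) follows from \eqref{cl}. Subtracting the relations \eqref{dec} and \eqref{req} for the two solutions shows that the quantities in (b) are $O(\zeta D+\sum_{j\le k}|\delta c_j|)$. So (b) follows from \eqref{dc}.

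Proposition~\ref{lin} gives $\|\delta\bs h\|_\cE\lesssim w$. With \eqref{dD}, we obtain $[N]\le o(1)[N]+C_T\Upsilon$, hence $[N]\le C_T\Upsilon$. This concludes the proof, because $\|\bs u-\tilde{\bs u}\|_\cE\lesssim D+\|\delta\bs h\|_\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By scaling we may assume that $\mu=1$ in type I. Conditions \eqref{B1} and \eqref{B2} imply \eqref{Mdef}, so $\Gamma_T\subset\cM(q^*)$. By \eqref{exp}, the inequalities \eqref{B2} are strict at all times $T'\le T$ for a solution in $\Gamma_T$. Hence $\Gamma_T\subset\Gamma_{T'}$. Conversely, every $\bs u\in\cM(q^*)$ is a pure two-bubble. The proof of Theorem~\ref{thm1} gives \eqref{cb} and \eqref{fin} for a model trajectory, which must be $q^*$. So $\bs u\in\Gamma_T$ for $|T|$ large. This proves (1).

By Propositions~\ref{ex} and \ref{un}, the map $\bs u(T)\mapsto c(T)$ is a bijection onto $\mathcal R_T$ with a Lipschitz inverse. It is itself Lipschitz, by the Lipschitz dependence in \eqref{dec}. This proves (2).

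An isometry fixing $z_1$ and $z_2$ fixes $q^*(t)$. By our choice of $Z$, it commutes with the decomposition \eqref{dec}. It therefore preserves $\Gamma_T$ and does not change $c(T)$. Proposition~\ref{un} gives (3).
\end{proof}

\begin{thebibliography}{99}
\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in space dimension 6}, Vietnam J. Math. 52 (2024).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008).
\bibitem{GJZ} J. Gu, J. Jendrej and L. Zhao, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension four}, arXiv:2606.04449.
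\bibitem{HK} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.
\bibitem{J18} J. Jendrej, \emph{Nonexistence of radial two-bubbles with opposite signs for the energy-critical wave equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (2018).
\bibitem{J19} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019); arXiv:1602.06524.
\bibitem{JL18} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).
\bibitem{JL23} J. Jendrej and A. Lawrie, \emph{Uniqueness of two-bubble wave maps in high equivariance classes}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{JLres} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).
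\bibitem{JM} J. Jendrej and Y. Martel, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5}, J. Math. Pures Appl. 139 (2020).
\bibitem{JZZ} J. Jendrej, C. Zhang and L. Zhao, \emph{Rigidity of the multi-bubble solutions to the energy critical wave equation in dimension five}, arXiv:2605.27994.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.
\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear wave equation in high dimensions}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{Ma} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005).
\bibitem{MM} Y. Martel and F. Merle, \emph{Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation}, arXiv:2609.09967.
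\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).
\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).
\bibitem{Zh} C. Zhang, \emph{Classification of pure multi-bubble solutions for the radial energy critical wave equation in dimensions four and five}, arXiv:2612.29592.
\end{thebibliography}

\end{document}
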